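\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\cu}{\mathfrak{c}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mc}{\mathcal}

\title[Area law at weak coupling]{Area law at weak coupling for the Georgi--Glashow model and center-stabilized lattice Yang--Mills}
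\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Wilson's area law at arbitrarily weak gauge coupling for three-dimensional $\SU(N)$ lattice gauge theory with an adjoint Higgs field, as predicted by Polyakov in 1977. The result holds for every inverse gauge coupling $\beta$, provided the Higgs coupling is at least $\max(\kappa_0,\beta^{1-1/500})$. We also prove area law at weak coupling for four-dimensional $\SU(N)$ lattice Yang--Mills theory with one compact direction and a center-stabilizing term. In these regimes the gauge theory of the center $\Z_N$ does not confine, so comparison with the center gives no area law. The proof shows instead that the partition function of a large block nearly factorizes over units of center flux passing through its boundary.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Wilson's area law \cite{W74} is the standard criterion for quark confinement in lattice gauge theory. Osterwalder and Seiler \cite{OS78} proved it at strong coupling. Cao, Nissim and Sheffield \cite{CNSa,CNSb} recently extended it to a strong coupling range that does not shrink with $N$ in 't Hooft's scaling. The second of their papers uses the slab criterion of Durhuus and Fr\"ohlich \cite{DF80}. The continuum limit, however, is taken at weak coupling, and that is where one would like to know that $\SU(N)$ theories confine.

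The available results at weak coupling come from the center of the gauge group. A theory confines if the gauge theory of its center does \cite{F79,MP79}. In three dimensions the $\UU(1)$ theory obeys area law at all couplings. This was proved by G\"opfert and Mack \cite{GM82} for the Villain action, and recently by Tomar \cite{T26} for the Wilson action, which also settles the case of $\UU(N)$; see \cite{C26} for a short proof of the earlier logarithmic bound. The center of $\SU(N)$ is finite, and its gauge theory deconfines at weak coupling. Confinement for $\SU(N)$ must then have another source.

Polyakov \cite{P77} found such a source in the three-dimensional Georgi--Glashow model, in which an $\SU(2)$ gauge field is coupled to an adjoint Higgs field. He argued that monopoles produce an area law however weak the coupling is. \"Unsal and Yaffe \cite{UY08} applied the same reasoning to four-dimensional Yang--Mills theory on a circle, with an extra term in the action that stabilizes the center symmetry. Both arguments are semiclassical. The closest rigorous result we know is \cite{T26}, which treats the Georgi--Glashow model at infinite Higgs coupling, where it is exactly the $\UU(1)$ theory. In this paper we prove area law for both non-Abelian models.

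We now introduce the models. Let $\Lambda=(\Z/L\Z)^3$ with $L$ even. Let $G$ be a compact Lie group of unitary matrices, acting orthogonally on a Euclidean space. Let $\mc H$ be a compact $G$-invariant submanifold of that space, without boundary, and let $V:\mc H\to[0,\infty)$ be smooth and $G$-invariant. A configuration assigns $Q_e\in G$ to each positively oriented edge and $\phi_x\in\mc H$ to each vertex. The action is
\begin{equation}\label{eq:action}
S(Q,\phi):=\frac\beta2\sum_p|Q_p-I|^2+\frac\kappa2\sum_{e=(x,x')}|\phi_x-Q_e\phi_{x'}|^2+h\sum_xV(\phi_x).
\end{equation}
Here $Q_p$ is the product around the plaquette $p$, and $\frac12|Q_p-I|^2=\operatorname{Re}\Tr(I-Q_p)$. Thus our $\beta$ is the $N\beta$ of \cite{CNSb}. We write $\langle\cdot\rangle$ for expectation under $Z^{-1}e^{-S}dQ\,d\phi$, where $dQ$ and $d\phi$ are products of normalized Haar and Riemannian measures.

\begin{definition}[Area law]
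Fix a unitary representation $\mathsf r$ of $G$; for $\SU(N)$ we take the defining one. For a loop $\ell=e_1\cdots e_j$ let $W_\ell:=\tr\mathsf r(Q_{e_1}\cdots Q_{e_j})$, where $\tr$ is the normalized trace. We say that \emph{area law holds} if there are $C,c>0$ such that
\[
|\langle W_\ell\rangle|\le C\exp(-c\area(\ell))
\]
for all even $L$ and all rectangular loops $\ell$ in $\Lambda$ with sides at most $L/2$.
\end{definition}

Set $\epsilon_0:=1/500$. The following two theorems are our main results.

\begin{theorem}[Georgi--Glashow model]\label{thm:GG}
Let $N\ge2$ and $G=\SU(N)$. Let $\mc H$ be any nonzero adjoint orbit in $\mathfrak{su}(N)$, and let $V=0$. There is $\kappa_0$ such that area law holds for every $\beta\ge0$ and every $\kappa\ge\max(\kappa_0,\beta^{1-\epsilon_0})$.
\end{theorem}

For $N=2$ the orbit is a sphere, and this is the usual lattice Georgi--Glashow model with a Higgs field of fixed length.

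\begin{theorem}[Center-stabilized Yang--Mills]\label{thm:UY}
Let $N\ge2$ and $N_t\ge1$. Consider $\SU(N)$ lattice gauge theory on $\Lambda\times\Z/N_t\Z$ with action
\[
\beta\sum_p\operatorname{Re}\Tr(I-Q_p)+h\sum_{x\in\Lambda}\sum_{j=1}^{\lfloor N/2\rfloor}|\Tr\Omega_x^j|^2,
\]
where $\Omega_x$ is the product of the edge variables around $\{x\}\times\Z/N_t\Z$. There is $\beta_0=\beta_0(N,N_t)$ such that area law holds for loops in $\Lambda\times\{0\}$ whenever $\beta\ge\beta_0$ and $\beta^{1-\epsilon_0}\le h\le\beta^{1+\epsilon_0}$.
\end{theorem}

Both are cases of one theorem, whose hypothesis concerns only the classical vacuum.

\begin{assumption}\label{ass}
(i) The zero set of $V$ is a single orbit $G\phi_*$, and $V(\phi)\ge c\dist(\phi,G\phi_*)^2$ for some $c>0$.

(ii) Let $K$ be the stabilizer of $\phi_*$. There is $\tau$ in the Lie algebra of $K$, commuting with all of $K$, such that $z:=e^\tau$ is central in $G$, has finite order $N_0$, and acts trivially on $\mc H$. Moreover $\mathsf r(z)=\zeta I$ with $\zeta\ne1$.
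\end{assumption}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass} there is $b_0$ such that area law holds whenever $\beta\ge0$ and
\begin{equation}\label{eq:regime}
b:=\max(\beta,\kappa,h)\ge b_0,\qquad \min(\kappa,h)\ge b^{1-\epsilon_0}.
\end{equation}
\end{theorem}

\begin{remark}
At finite $\kappa$ the Georgi--Glashow model contains charged vector fields, the $W$ bosons. They reduce the center symmetry from $\UU(1)$ to $\Z_2$, and they are expected to destroy the area law for even charges however heavy they are \cite{AG98}. Their mass in lattice units is of order $(\kappa/\beta)^{1/2}$. Theorem \ref{thm:GG} allows this mass to tend to zero as $\beta\to\infty$. It also allows the unbroken group $K$ to be non-Abelian.
\end{remark}

\begin{remark}
Taking $\mc H$ to be a point and $\tau=\pi iI$ gives area law on tori at every $\beta$ for any $G$ containing the scalar matrices. In boxes with free boundary conditions this is a theorem of \cite{T26}, which also gives explicit constants. We do not use \cite{T26} or \cite{GM82}.
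\end{remark}

\begin{remark}
The case $\kappa=0$ of pure $\SU(N)$ Yang--Mills theory remains open. Our constants depend on the couplings, and we obtain neither Polyakov's formula for the string tension nor a mass gap. In Theorem \ref{thm:UY} the extent $N_t$ is fixed before $\beta$, and $h$ is larger than the value of order one considered in \cite{UY08}.
\end{remark}

The idea of the proof is to cut $\Lambda$ into large blocks and condition on their walls, up to multiplication by powers of $z$. Center flux may then pass from one block to the next through certain wall plaquettes, which we call pinholes. Inside a block this flux can spread out along the circle $\{e^{s\tau}\}$. The cost is finite, because $\sum_{x\ne0}|x|^{-4}$ converges in three dimensions. Furthermore, $N_0$ units of flux can end on a monopole. It follows that distant pinholes contribute almost independently to the partition function of the block. If a face has many pinholes, then with high probability one of them lets flux through at no cost at all, and area law follows from a percolation estimate.

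The view that confinement comes from condensed center flux is due to 't Hooft \cite{tH78} and to Mack and Petkova \cite{MP80}, who also introduced conditioning on walls up to the center. Our final step uses slabs as in \cite{DF80}, together with an Edwards--Sokal coupling \cite{ES88}.

The paper is organized as follows. In Section \ref{sec:criterion} we define block factorization and show that it implies area law. In Section \ref{sec:mixing} we show that the massive fields mix exponentially outside a sparse set of defects. In Section \ref{sec:factor} we verify block factorization and deduce the three theorems.

\section{Block Factorization Implies Area Law}\label{sec:criterion}

We first pass to the unitary gauge. Let $\Sigma_1\subseteq\mc H$ be the exponential image of a small ball normal to the orbit at $\phi_*$. By the tubular neighborhood theorem, there is a $K$-invariant probability measure $\nu_1$ such that $g\psi$ is uniform on $\mc H$ when $\psi\sim\nu_1$ and $g$ is an independent Haar element of $G$. It has a smooth positive density on $\Sigma_1$, and its remaining part is the uniform measure restricted to $\mc H\setminus G\Sigma_1$.

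Likewise, let $\Sigma_2\subseteq G$ be the exponential image of a small ball normal to $K$ at $I$. There is a probability measure $\nu_2$, invariant under conjugation by $K$, such that $wt$ is Haar on $G$ when $w\sim\nu_2$ and $t$ is an independent Haar element of $K$. It has a smooth positive density on $\Sigma_2$, and its remaining part is Haar measure restricted to $G\setminus\Sigma_2K$. Either slice may be a single point.

Since $S$ and $W_\ell$ are gauge invariant, we may therefore take
\[
\phi_x=\psi_x,\qquad Q_e=w_et_e,
\]
with a priori measure $\prod\nu_1(d\psi_x)\prod\nu_2(dw_e)\,dt_e$. We use these variables from now on. The action and the a priori measure remain invariant under $K$-valued gauge transformations
\begin{equation}\label{eq:gauge}
t_{(x,x')}\mapsto g_xt_{(x,x')}g_{x'}^{-1},\qquad w_{(x,x')}\mapsto g_xw_{(x,x')}g_x^{-1},\qquad\psi_x\mapsto g_x\psi_x.
\end{equation}

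\begin{notation}[Massive fields]
A \emph{position} $v$ is a vertex or an edge. We write $y_v$ for $\psi_v$ or $w_v$, and $\nu$ for $\nu_1$ or $\nu_2$. On the slices we identify $y_v$ with its exponential coordinate, so that $y_v=0$ means $\phi_*$ or $I$. Off the slices we set $|y_v|:=1$. If $g_x$ is a power of $z$, then \eqref{eq:gauge} does not change the massive fields based at $x$.
\end{notation}

A partition into \emph{$M$-blocks} is obtained by cutting each of the three coordinate circles into at least two intervals with integer lengths in $[M,2M)$. Blocks are closed boxes, and the union of their faces forms the \emph{walls}. A \emph{boundary condition} $\xi$ for a block $B$ consists of the values of $t$ and $y$ on $\partial B$. Positions of $B$ not contained in $\partial B$ are \emph{interior}.

Share each term of \eqref{eq:action} equally among the unit cubes $\cu$ containing it. This gives $S=\sum_\cu S_\cu$, and we set $S_B:=\sum_{\cu\subseteq B}S_\cu$. Let $Z_B(\xi)$ be the integral of $e^{-S_B}$ over all interior variables.

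Suppose that $k$ plaquettes, the \emph{pinholes}, have been chosen on each face. Let $\mc I$ be the set of the $6k$ pinholes of $B$. A \emph{twist} is a field $\sigma_e=z^{a_e}$ on the edges of $\partial B$, with $a_e\in\Z_{N_0}$, whose flux $\dd a$ vanishes away from the pinholes. It acts on boundary conditions by $t_e\mapsto t_e\sigma_e$. Its outward flux $n(\sigma)$ lies in
\[
\mc N:=\Big\{n\in\Z_{N_0}^{\mc I}:\sum_in_i=0\Big\}.
\]
Since $\partial B$ is a sphere, every $n\in\mc N$ occurs, and two twists with the same flux differ by a gauge transformation with values in the powers of $z$. So we may define $Z_B(\xi;n):=Z_B(\sigma\xi)$ for any $\sigma$ with $n(\sigma)=n$.

\begin{definition}
A function $g$ on $\mc N$ is \emph{$A$-split} if $g(n)=\prod_{i\in\mc I}g_i(n_i)$ with positive factors, and $\max g_i\le A\min g_i$ for all but at most $k/4$ of the pinholes $i$.
\end{definition}

\begin{definition}[Block factorization]\label{def:BF}
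We say that \emph{block factorization holds} if for every $\epsilon\in(0,1)$ there is $A$ such that for every $k$ there is $M$ with the following property. For every even $L$ and every partition into $M$-blocks, one can choose $k$ pinholes on each face, and a measurable set of \emph{tame} boundary conditions for each block, so that:
\begin{enumerate}
\item[(a)] For every set $\mc A$ of blocks, the probability that no block of $\mc A$ has a tame boundary condition is at most $\epsilon^{|\mc A|}$.
\item[(b)] For every $B$ and $\xi$ there is a finite or countable decomposition
\[
Z_B(\xi;\cdot)=g^0+\sum_{\alpha\ge1}g^\alpha.
\]
Here each $g^\alpha$ with $\alpha\ge1$ is $A$-split, $g^0\ge0$, and $g^0(n(\sigma))\le\epsilon Z_B(\xi;n(\sigma))$ whenever $\sigma\xi$ is tame.
\end{enumerate}
\end{definition}

It is essential that $A$ does not depend on $k$.

\begin{theorem}\label{thm:criterion}
Block factorization implies area law.
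\end{theorem}

\begin{proof}
Take $\epsilon=24^{-18}$ and the corresponding $A$. Choose $k$ with $(1-A^{-2})^{k/2}\le\epsilon$, and take the corresponding $M$. Let $\ell$ have sides $R\le T$, and call the direction of the longer side vertical.

Suppose first that $R<M$. Condition on the configuration up to multiplication of the $T$ edges of one vertical side by powers of $z$. No two of these edges share a plaquette. The $T$ powers are therefore independent, and each takes every value with probability bounded below. Since $\zeta\ne1$, we get $|\langle W_\ell\rangle|\le e^{-cT}\le e^{-cRT/M}$.

Now let $R\ge M$. Choose a partition into $M$-blocks such that $\ell$ runs along edges of blocks. Consider the finite group of twists of all the walls, and condition on the orbit of the wall configuration under this group. Fix a representative $\xi$ of the orbit. The wall configuration is then $\sigma\xi$, where $\sigma$ has law proportional to $\prod_BZ_B(\xi;n_B(\sigma))$.

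Given $\sigma$, independently give each block the label $\alpha$ with probability $g^\alpha(n_B(\sigma))/Z_B(\xi;n_B(\sigma))$. Given the labels, $\sigma$ has law proportional to $\prod_Bg^{\alpha_B}(n_B(\sigma))$. Consider a face whose two blocks have nonzero labels. The flux $n_i$ through one of its pinholes enters this product only through a factor $G_i(n_i)$. For at least $k/2$ of these pinholes we have $\max G_i\le A^2\min G_i$. Independently declare each pinhole of such a face \emph{open} with probability $\min G_i/G_i(n_i)$. Call a face open if it has an open pinhole, and call all other faces closed. Given the labels and the open pinholes, the weight of $\sigma$ depends only on its fluxes through the pinholes that are not open.

The loop crosses at least $T':=\lceil T/2M\rceil$ horizontal slabs of blocks. In each slab, form the graph whose vertices are the vertical block edges and whose edges are the vertical faces. It has degree four. The two vertices belonging to $\ell$ are at graph distance at least $R':=\lceil R/2M\rceil$, because $R\le L/2$.

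Suppose that in some slab these two vertices are not joined by closed faces, and let $\mc C$ be the closed cluster of one of them. On each block edge in $\mc C$, put $\sigma'=z$ on the lowest lattice edge, oriented upward. Put $\sigma'=I$ on all other lattice edges contained in block edges. The product of $\sigma'$ around a face is trivial unless the face has exactly one side in $\mc C$, and such a face is open. Each face is a disc, so $\sigma'$ extends to a twist whose flux is supported on open pinholes. Multiplication by $\sigma'$ preserves the conditional law and multiplies $W_\ell$ by $\zeta^{\pm1}$. The conditional expectation of $W_\ell$ is therefore zero.

Thus $|\langle W_\ell\rangle|$ is at most the probability that each of $T'$ slabs contains a self-avoiding path of $R'$ closed faces starting at a given vertex. With $j=R'T'$, there are at most $4^j$ such families of paths, and each consists of $j$ distinct faces. A closed face is of at least one of three types:
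\begin{itemize}
\item it borders a block that is not tame;
\item it borders a tame block with label $0$;
\item both its blocks have nonzero labels, and it has no open pinhole.
\end{itemize}
If $j$ given faces are closed, then at least $j/3$ of them share a type. There are at most $3^j$ ways to select these faces together with an adjacent block for each, and at least $j/18$ of the selected blocks are distinct. By (a), (b) and the choice of $k$, the $j$ faces are all closed with probability at most $3\cdot3^j\epsilon^{j/18}$. Hence
\[
|\langle W_\ell\rangle|\le3\,(12\,\epsilon^{1/18})^j\le3\cdot2^{-RT/(4M^2)}.\qedhere
\]
\end{proof}

\section{Mixing of the Massive Fields}\label{sec:mixing}

In this section we assume \eqref{eq:regime} and take $b_0$ large. The constants $C,c$ depend only on the objects in Assumption \ref{ass}, and $o(1)$ denotes a quantity that tends to zero as $b\to\infty$, uniformly in everything else. Set
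\[
\lambda:=b^{-1/500},\qquad m:=\lceil b^{1/50}\rceil,\qquad\|y_v\|:=\sqrt b\,|y_v|,\qquad\|y\|_\cu^2:=\sum_{v\subseteq\cu}\|y_v\|^2.
\]
Note that $\lambda^{-1}\le m^{1/10}$. We have $S_\cu(t,0)=\frac\beta4\sum_{p\subseteq\cu}|t_p-I|^2$, and
\begin{gather}
S_\cu(t,y)\ge c\lambda\|y\|_\cu^2,\label{eq:S1}\\
\big|S_\cu(t,y)^{1/2}-S_\cu(t,0)^{1/2}\big|\le C\|y\|_\cu.\label{eq:S2}
\end{gather}
For \eqref{eq:S1}, use $V(\psi_x)\ge c|y_x|^2$ and, since $t_e\phi_*=\phi_*$,
\[
c|y_e|\le|\phi_*-w_e\phi_*|\le|\psi_x-Q_e\psi_{x'}|+C|y_x|+C|y_{x'}|.
\]
The bound \eqref{eq:S2} follows from the triangle inequality and $V(\psi_x)\le C|y_x|^2$. Finally, in the rescaled coordinates $\sqrt b\,y$ on the slices, the second derivatives of $S_\cu$ are $O(1)$ and the third derivatives are $O(b^{-1/2})$.

\begin{notation}
Fix a block $B$. Distances are in the supremum norm, and edges, plaquettes and cubes are located at their centers. Let $D_r(x)$ be the set of points of $B$ within distance $r$ of $x$. Partition $B$ into \emph{cells} by a grid of half-open cubes of side $m$. The distance between two cells is the distance between their labels in $\Z^3$. We write $\Delta^{(j)}$ for the union of the cells within distance $j$ of the cell $\Delta$.

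By \emph{data} we mean a field $t$ on $B$, a set $F$ of interior positions called \emph{free}, and fixed values of $y$ at all other positions. The data define the probability measure $\mu_F\propto e^{-S_B}\prod_{v\in F}\nu(dy_v)$. They are \emph{$u$-regular} in a region if $S_\cu(t,0)\le u$ for all cubes of $B$ meeting the region, and $\|y_v\|^2\le u$ for all fixed positions in it.
\end{notation}

We first show that the massive fields are small in a regular region, whatever happens outside it.

\begin{lemma}\label{lem:small}
Let $u\ge m^2$ and $v\in F$. If the data are $u$-regular in $D_m(v)$, then $\mu_F(\|y_v\|^2>m^4u)\le e^{-m}$.
\end{lemma}

\begin{proof}
For integers $0\le r\le m$, let $Y_r$ be the sum of $\|y_{v'}\|^2$ over $v'\in F\cap D_r(v)$. Fix $r<m$ and condition on the variables outside $F\cap D_r(v)$. Let $S'$ be the sum of $S_\cu$ over the cubes containing a position of $F\cap D_r(v)$. These cubes lie in $D_{r+1}(v)$. By \eqref{eq:S1}, $S'\ge c\lambda Y_r$.

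The event that $\|y_{v'}\|\le1$ throughout $F\cap D_r(v)$ has a priori probability at least $b^{-Cm^3}$. On this event $S'\le C(m^3u+Y_{r+1}-Y_r)$ by \eqref{eq:S2}, and the right side is determined by the conditioning. This bounds the conditional partition function from below. Since $\log b\le u$, it follows that
\[
\lambda Y_r\le C_1(m^3u+Y_{r+1}-Y_r)
\]
with conditional probability at least $1-e^{-m^2}$. So with probability at least $1-e^{-m}$ this holds for all $r<m$. With $Y_*:=C_1m^3u/\lambda$, it reads $(1+\lambda/C_1)(Y_r-Y_*)\le Y_{r+1}-Y_*$. As $Y_m\le Cbm^3$, we obtain
\[
\|y_v\|^2=Y_0\le Y_*+Cbm^3(1+\lambda/C_1)^{-m}\le m^4u.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cell}
Consider two sets of data with the same $t$ and $F$, which agree and are $m^6$-regular in $\Delta^{(3)}$. Then the two laws of $(y_v)_{v\in\Delta}$ are at total variation distance $o(1)$.
\end{lemma}

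\begin{proof}
By Lemma \ref{lem:small}, under either measure all variables in $\Delta^{(2)}$ satisfy $\|y_v\|\le m^5$ with probability $1-o(1)$. Condition on the variables outside $F':=F\cap\Delta^{(1)}$. It suffices to compare two measures $\mu_{F'}$ whose fixed values agree in $\Delta^{(1)}$ and satisfy $\|y_v\|\le m^5$ in $\Delta^{(2)}$. By Lemma \ref{lem:small} again, both give probability $1-o(1)$ to
\[
\mc E:=\{\|y_v\|\le m^7\text{ for all }v\in F'\}.
\]

There are $O(m^3)$ cubes containing a position of $F'$. For each of them, expand $S_\cu$ to second order at $y=0$ in the rescaled coordinates. Since $S_\cu(t,0)\le m^6$, the gradient is $O(m^3)$ by \eqref{eq:S2}. The Hessian is at least $c\lambda$. Indeed, for $\|y\|_\cu=m^4$ its quadratic form equals
\[
S_\cu(t,y)+S_\cu(t,-y)-2S_\cu(t,0)+O(m^{12}b^{-1/2})\ge c\lambda m^8
\]
by \eqref{eq:S1}. On $\mc E$ the Taylor remainders add up to $O(m^{24}b^{-1/2})=o(1)$, and the density of $\prod_{v\in F'}\nu$ is constant up to a factor $1+o(1)$.

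The quadratic approximation defines a Gaussian measure with covariance $P^{-1}$ and mean $-P^{-1}J$. Here $c\lambda\le P\le C$, the matrix $P$ couples only positions within distance $1$, and the entries of $J$ are $O(m^5)$. The mean has Euclidean norm at most $C\lambda^{-1}m^{13/2}=o(m^7)$. So the Gaussian also gives probability $1-o(1)$ to $\mc E$, and it is within $o(1)$ of $\mu_{F'}$ in total variation.

The two Gaussians have the same $P$, and their vectors $J$ differ only at distance at least $m-1$ from $\Delta$. By the series $P^{-1}=C^{-1}\sum_{j\ge0}(1-P/C)^j$, their means on $\Delta$ differ in norm by at most $m^C(1-c\lambda)^{m-1}=o(1)$. Their common covariance on $\Delta$ is at least $c$, and the lemma follows.
\end{proof}

A \emph{chain at $x$} is a sequence $\gamma$ of $|\gamma|\ge0$ distinct cells in which the first is within distance $7$ of the cell of $x$, and consecutive cells are within distance $7$. There are at most $15^{3j}$ chains of length $j$. Set $\delta:=(8\cdot15^3)^{-1}$. Call a cell \emph{rough} if the data are not $m^2$-regular in it. The next proof adapts the disagreement percolation method of van den Berg and Maes \cite{BM94}.

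\begin{prop}[Mixing]\label{prop:mix}
Let $r\ge1$. Given data with free set $F$, define $\mu_{F\cap D_r(x)}$ by setting the free variables outside $D_r(x)$ to zero. The laws of $(y_v)_{v\in D_1(x)}$ under $\mu_F$ and $\mu_{F\cap D_r(x)}$ are at total variation distance at most
\[
4\cdot2^{-r/(7m)}\sum_\gamma2^{|\gamma|}\delta^{\#\{\text{cells of }\gamma\text{ that are not rough}\}},
\]
where the sum is over chains at $x$ contained in $D_r(x)$.
\end{prop}

\begin{proof}
By conditioning, it suffices to couple two fields $y,y'$ with free set $F\cap D_r(x)$ whose fixed values agree in $D_r(x)$. Call a cell \emph{outer} if it is not contained in $D_r(x)$. Initially the \emph{dirty} cells are the rough ones and the outer ones. At any stage, let $\mc C$ be the set of dirty cells joined to an outer cell by a sequence of dirty cells with steps of length at most $7$.

As long as there is an unrevealed cell $\Delta$ at distance exactly $4$ from $\mc C$, reveal $y$ and $y'$ on $\Delta$, using an optimal coupling of their conditional laws. Declare $\Delta$ dirty if $y\ne y'$ on $\Delta$, or if $\|y_v\|^2>m^6$ for some $v\in\Delta$. In that case $\Delta$ joins $\mc C$. Just before $\Delta$ is revealed, $\Delta^{(3)}$ contains no dirty cell, since such a cell would belong to $\mc C$. So Lemma \ref{lem:cell} applies, and the conditional probability that $y\ne y'$ on $\Delta$ is $o(1)$.

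When the procedure stops, all cells at distance $4$ from $\mc C$ are revealed and are not dirty. All disagreements between fixed or revealed values lie in $\mc C$. By the Markov property, we can complete the coupling so that $y=y'$ on every cell at distance at least $4$ from $\mc C$. Hence a disagreement in $D_1(x)$ forces $\mc C$ to come within distance $4$ of the cell of $x$. Following $\mc C$ from there and stopping just before the first outer cell, we obtain a chain at $x$ of dirty cells. It is contained in $D_r(x)$ and has length at least $r/(7m)-2$.

It remains to show that $j\ge1$ given cells, none of them rough or outer, all become dirty with probability at most $\delta^j$. They must all be revealed, so we may assume that the original data are $m^2$-regular in $\Delta^{(3)}$ for each of them. Any $j'$ of them all show a disagreement with probability at most $o(1)^{j'}$. Next, among any $j'$ of them we can find $j'/8$ at mutual distance at least $2$. For each such $\Delta$, condition on $y$ outside $\Delta^{(1)}$ and apply Lemma \ref{lem:small} with $u=m^2$. This shows that all $j'$ cells contain a value $\|y_v\|^2>m^6$ with probability at most $(Cm^3e^{-m})^{j'/8}$. One of the two causes accounts for at least half of the $j$ cells, so the probability in question is at most $2^{j+1}o(1)^{j/2}\le\delta^j$.
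\end{proof}

We finish the section by showing that irregular data are rare under the full measure.

\begin{definition}
A \emph{block configuration} $X$ consists of $t$ on $B$ and $y$ on $\partial B$. A cube $\cu\subseteq B$ is a \emph{defect} of $X$ if $S_\cu(t,0)>m^2/4$, or if it contains a position $v\subseteq\partial B$ with $\|y_v\|^2>m^2$. A cell is \emph{marked} if it meets a defect. For $x\in B$, set
\[
\rho_x(X):=\sum_{\gamma\text{ chain at }x}2^{|\gamma|}\delta^{\#\{\text{unmarked cells of }\gamma\}}\ \ge1.
\]
\end{definition}

\begin{lemma}\label{lem:moment}
For any set $\mc A$ of blocks and any points $x_B\in B$, we have $\langle\prod_{B\in\mc A}\rho_{x_B}\rangle\le2^{|\mc A|}$, where $\rho_{x_B}$ is computed in the block $B$.
\end{lemma}

\begin{proof}
The $S_\cu$ are gauge invariant, so we may compute their law in the variables $(Q,\phi)$. Given the variables in two opposite lattice planes, the two halves of the torus are independent and their laws are mirror images. Thus the measure is reflection positive. The chessboard estimate \cite{FILS78} states that if the functions $f_\cu\ge0$ depend only on the variables in $\cu$ and are carried to one another by these reflections, then $\langle\prod_{\cu\in\mc D}f_\cu\rangle\le\langle\prod_{\text{all }\cu}f_\cu\rangle^{|\mc D|/L^3}$ for every set $\mc D$ of cubes.

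Take $f_\cu=e^{S_\cu/2}$. Restricting all variables to within $b^{-1/2}$ of $I$ and $\phi_*$ shows that $\langle e^{S/2}\rangle\le Z^{-1}\le b^{CL^3}$. Therefore
\[
\PP(S_\cu>m\text{ for all }\cu\in\mc D)\le e^{-m|\mc D|/3}.
\]
If $S_\cu(t,y)\le m$, then \eqref{eq:S1} and \eqref{eq:S2} bound both $\|y\|_\cu^2$ and $S_\cu(t,0)$ by $Cm/\lambda$, so $\cu$ is not a defect. A cube meets at most eight cells of its block. So $j$ given cells, from any blocks, are all marked with probability at most $(Cm^3)^je^{-mj/24}\le\delta^j$. It follows that the product of $\delta+\one_{\{\Delta\text{ marked}\}}$ over $j$ distinct cells has mean at most $(2\delta)^j$. Summing over one chain in each block gives the bound $\big(\sum_{j\ge0}(4\cdot15^3\delta)^j\big)^{|\mc A|}=2^{|\mc A|}$.
\end{proof}

\section{Block Factorization}\label{sec:factor}

\begin{prop}\label{prop:BF}
Suppose that Assumption \ref{ass} and \eqref{eq:regime} hold, with $b_0$ as in Section \ref{sec:mixing}. Then block factorization holds.
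\end{prop}

We first deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Proposition \ref{prop:BF} with Theorem \ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GG}]
Fix $\phi_*\in\mc H$. Let $\Pi$ be the projection onto one of its eigenspaces, and let $r$ be the rank of $\Pi$. Then $0<r<N$, because $\phi_*$ is traceless and nonzero. The matrix $\tau:=2\pi i(\Pi-\frac rNI)$ lies in the Lie algebra of $K$ and commutes with $K$, and $e^\tau=e^{-2\pi ir/N}I\ne I$. So Assumption \ref{ass} holds. Apply Theorem \ref{thm:main} with $h=\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:UY}]
Take $G=\SU(N)^{N_t}$, as a group of block diagonal matrices, and $\mc H=\SU(N)^{N_t}$ with the action $(g\phi)_j=g_j\phi_jg_{j+1}^{-1}$ for $j\in\Z/N_t\Z$. Let $Q_e$ list the $N_t$ edge variables above $e$, and let $\phi_x$ list those on the circle above $x$. The action becomes \eqref{eq:action} with $\kappa=\beta$ and $V=\sum_{j=1}^{\lfloor N/2\rfloor}|\Tr\Omega^j|^2$, where $\Omega=\phi_0\cdots\phi_{N_t-1}$. The orbits in $\mc H$ correspond to the conjugacy classes of $\Omega$.

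Let $s_j$ be the elementary symmetric functions of the eigenvalues of $\Omega$. Newton's identities and the relation $s_{N-j}=\overline{s_j}$ give $|s_j|\le C\sqrt V$ for $0<j<N$. They also show that $V=0$ exactly when $\Omega$ has characteristic polynomial $x^N+(-1)^N$. This polynomial has simple roots, so any $\Omega$ is within $C\sqrt V$ of the corresponding conjugacy class. Adjusting the last component of $\phi$ gives Assumption \ref{ass}(i).

Take $\phi_*=(I,\dots,I,\Omega_*)$ with $\Omega_*$ diagonal. Then $K$ consists of the constant sequences of diagonal matrices. Part (ii) holds with every component of $\tau$ equal to $2\pi i(\Pi-\frac1NI)$, where $\Pi$ is a diagonal projection of rank one, and with $\mathsf r(g)=g_0$. Finally, the hypotheses on $\beta$ and $h$ imply \eqref{eq:regime}.
\end{proof}

We turn to the proof of Proposition \ref{prop:BF}. The couplings are now fixed. We use an additional integer $k'\ge6k$, and $M$ is always large in terms of $k$ and $k'$. Constants $C,c$ may depend on the couplings, but not on $k,k',M,L$. Constants $C',c'$ may also depend on $k$ and $k'$.

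Choose $k+k'+1$ plaquettes on each face, at distance at least $c'M$ from one another and from the boundary of the face. Let $k$ of them be the pinholes. For a block $B$, use the remaining plaquettes of one of its faces to form a set $\mc J$ of size $k'$ and one further plaquette $o$. The elements of $\mc I\cup\mc J\cup\{o\}$ are the \emph{sites} of $B$. The sites in $\mc J$ will carry monopoles, and $o$ is a reference point. Let $d_x$ be the distance from $x$ to the nearest site. Set
\[
\Gamma:=\Big\{q\in\Z^{\mc I\cup\mc J\cup\{o\}}:\sum_iq_i=0\Big\},\qquad\Gamma_0:=\{q\in\Gamma:|q_i|\le N_0\text{ for all }i\}.
\]

We now spread out the flux through each site $i$. Choose a cube of $B$ uniformly at random. Join it to $i$ by a path of adjacent cubes of $B$ that stays within bounded distance of the straight segment, and leave $B$ through $i$. Let $f_i(p)$ be the expected signed number of crossings of the plaquette $p$. The starting cubes whose path can cross $p$ lie in a cone of solid angle $O((1+\dist(p,i))^{-2})$ with vertex at $i$. Hence $|f_i(p)|\le C(1+\dist(p,i))^{-2}$.

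For $q\in\Gamma$, the uniform sources cancel in $f(q):=\sum_iq_if_i$. So $f(q)$ is a closed real $2$-form on $B$. Its outward flux is $q_i$ at each site $i$, and zero on the rest of $\partial B$. For $q\in\Gamma_0$ we have
\begin{equation}\label{eq:flux}
|f(q)_p|\le C(1+d_p)^{-2}+C'M^{-2}\le C'(1+d_p)^{-2}.
\end{equation}
If $q$ has at most two nonzero entries, then $|f(q)_p|\le C(1+d_p)^{-2}$.

Choose a real $1$-form $a(q)$ on $B$ with $\dd a(q)=f(q)$ and with integer values on $\partial B$. To find one, take an integer primitive on the sphere $\partial B$ and a real primitive on $B$, and correct the latter by a gradient. Making this choice on a basis of $\Gamma$, we may assume that $a(q)$ is additive in $q$. Then $\Gamma$ acts on block configurations by
\[
X\mapsto q\cdot X,\qquad t_e\mapsto t_ee^{a(q)_e\tau}.
\]
Since $\tau$ commutes with $K$, this multiplies $t_p$ by $e^{f(q)_p\tau}$. On $\partial B$ it multiplies $t$ by powers of $z$, with flux $q$ modulo $N_0$. If $q\in N_0\Gamma$, it does not change the boundary condition at all; such a move inserts monopoles next to the wall.

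Let $Z(X)$ be the integral of $e^{-S_B}$ over the interior massive fields, and set
\[
\Phi_X(q):=\log Z(q\cdot X)-\log Z(X).
\]
A function $\sum_x\omega_x\rho_x(X)$ with deterministic coefficients $\omega_x\ge0$ will be called a \emph{$\rho$-sum} of \emph{mass} $\sum_x\omega_x$.

\begin{lemma}[Approximate additivity]\label{lem:add}
There are $\rho$-sums $E_i$ of mass at most $C$, one for each site, and a $\rho$-sum $\eta$ of mass at most $C'/\log M$, with the following property. For each $X$ there are numbers $u_i$ and functions $\theta_i$ on $\{-N_0,\dots,N_0\}$, measurable in $X$, such that $u_o=0$, $\theta_i(0)=0$, and
\[
|\theta_i(s)-u_is|\le E_i,\qquad\Big|\Phi_X(q)-\sum_i\theta_i(q_i)\Big|\le\eta\quad\text{for all }q\in\Gamma_0.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: local terms.} List the interior positions as $v_1,v_2,\dots$ and let $F_j:=\{v_1,\dots,v_j\}$. Let $Z_F(X)$ be the integral of $e^{-S_B}$ over the massive fields in $F$, with the other interior massive fields set to zero. Then
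\[
\log Z(X)=\sum_x\Psi_x(X),
\]
where $x$ runs over cubes and interior positions. The term of a cube is $-S_\cu$, evaluated with the interior massive fields at zero. The term of $v_j$ is $\log(Z_{F_j}/Z_{F_{j-1}})$. For $r\ge1$, define $\Psi_{x,r}$ in the same way after intersecting $F_j$ and $F_{j-1}$ with $D_r(x)$. For cubes set $\Psi_{x,r}:=\Psi_x$. We claim that
\begin{equation}\label{eq:local}
|\Psi_x(q\cdot X)-\Psi_{x,r}(q\cdot X)|\le C\rho_x(X)e^{-cr}\qquad(q\in\Gamma_0,\ 1\le r\le\sqrt M).
\end{equation}

The ratio $Z_{F_j}/Z_{F_{j-1}}$ is the expectation under $\mu_{F_{j-1}}$ of a function of the variables in $D_1(v_j)$ with values in $[c,C]$. The truncated ratio is the expectation of the same function under $\mu_{F_{j-1}\cap D_r(v_j)}$. So we may apply Proposition \ref{prop:mix}. Passing from $X$ to $q\cdot X$ changes $S_\cu(t,0)^{1/2}$ by at most $C\max_{p\subseteq\cu}|f(q)_p|$. By \eqref{eq:flux}, every rough cell for $q\cdot X$ is therefore either marked for $X$ or within distance $C$ of a site. The sites are $c'M$ apart, so $D_r(x)$ contains at most $C$ cells of the second kind. Thus the sum over chains in Proposition \ref{prop:mix} is at most $\delta^{-C}\rho_x(X)$, which proves \eqref{eq:local}.

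\emph{Step 2: dependence on the flux.} The function $\Psi_{x,r}$ depends on $t$ only in a lattice box $B'\subseteq D_{r+2}(x)$. For $r\le\sqrt M$ this box does not meet two opposite faces of $B$. So it has a corner lying on every face of $B$ that it meets. For a vertex $x'\in B'$, let $\chi(x')$ be the sum of $a(q)$ along the path from this corner to $x'$ that moves in the three coordinate directions in order.

If $x'\in\partial B$, this path stays in $\partial B$, so $\chi(x')$ is an integer. Extend $\chi$ by zero outside $B'$. The gauge transformation \eqref{eq:gauge} with $g=e^{\chi\tau}$ then fixes the massive fields on $\partial B$. It also preserves $\nu$ and the value $y_v=0$, so it leaves every $Z_F$ unchanged. Writing $\alpha(q):=a(q)-\dd\chi$ on $B'$, we get
\[
\Psi_{x,r}(q\cdot X)=\Psi_{x,r}(te^{\alpha(q)\tau}),\qquad\max_{B'}|\alpha(q)|\le Cr\max_{B'}|f(q)|.
\]
The bound holds because each value of $\alpha(q)$ is the flux of $f(q)$ through a strip of at most $Cr$ plaquettes. Also $\alpha(q)$ is additive in $q$.

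For a position $x$, the function $\Psi_{x,r}$ is a difference of two logarithms of partition functions, each with $O(r^3)$ terms in the action. Differentiating under the integral gives, for all $t$, all $x$ and $j=1,2$,
\begin{equation}\label{eq:deriv}
\Big|\frac{d^j}{ds^j}\Psi_{x,r}(te^{s\alpha(q)\tau})\Big|\le C\Big(r^4\max_{B'}|f(q)|\Big)^j.
\end{equation}

\emph{Step 3: summation.} Take $r=r_x:=(1+d_x)^{1/16}$, and let $\mc L_x(q)$ be the first derivative in \eqref{eq:deriv} at $s=0$. It is additive in $q$, so $\sum_x\mc L_x(q)=\sum_iu_iq_i$ on $\Gamma$ for unique numbers $u_i$ with $u_o=0$. Set
\[
\mc R_x(q):=\Psi_x(q\cdot X)-\Psi_x(X)-\mc L_x(q).
\]
By \eqref{eq:flux}, \eqref{eq:local} and \eqref{eq:deriv}, for $q\in\Gamma_0$ we have
\begin{equation}\label{eq:rem}
|\mc R_x(q)|\le C\rho_xe^{-cr_x}+C'r_x^8(1+d_x)^{-4}\le C'\rho_x(1+d_x)^{-7/2}.
\end{equation}
If $q$ has at most two nonzero entries, this holds with $C$ in place of $C'$.

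Let $r_*:=(\log M)^2$. For each site $i$ fix another site $i'$, and put $q^{(i)}:=q_i(\one_i-\one_{i'})$. Define
\[
\theta_i(q_i):=u_iq_i+\sum_{x\in D_{r_*}(i)}\mc R_x(q^{(i)}),\qquad E_i:=C\sum_{x\in D_{r_*}(i)}\rho_x(1+d_x)^{-7/2}.
\]
Then $|\theta_i(s)-u_is|\le E_i$ by \eqref{eq:rem}. The mass of $E_i$ is at most $C$, because $7/2$ exceeds the dimension.

On $D_{3r_*}(i)$ we have $|f(q-q^{(i)})|\le C'M^{-2}$. Apply \eqref{eq:local} with $r=r_*$, and apply \eqref{eq:deriv} with $j=1$ to $q-q^{(i)}$, both for $r=r_*$ and for $r=r_x$. This gives
\[
|\mc R_x(q)-\mc R_x(q^{(i)})|\le C'\rho_x\,(e^{-cr_*}+r_*^4M^{-2})\qquad\text{for }x\in D_{r_*}(i).
\]
Let $\eta$ be the sum of these bounds over all $x$ with $d_x\le r_*$, plus the sum of the bounds \eqref{eq:rem} over all $x$ with $d_x>r_*$. Its mass is at most $C'r_*^{-1/2}=C'/\log M$.
\end{proof}

Two tasks remain. We must bound the coefficients $u_i$. We must also replace the constraint $\sum q_i=0$ in $\Z$ by the constraint modulo $N_0$ that defines $\mc N$. The monopole moves accomplish both.

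\begin{proof}[Proof of Proposition \ref{prop:BF}]
\emph{Step 1: tame boundary conditions.} Write $\avg$ for an arithmetic mean, and set
\[
\Theta:=\avg_{i\in\mc I}E_i+\avg_{j\in\mc J}E_j+E_o+\eta\sqrt{\log M}.
\]
For large $M$ this is a $\rho$-sum of mass at most $C_*$, where $C_*$ does not depend on $k$ or $k'$. Let $\PP_\xi$ be the law of $X$ given the boundary condition $\xi$. It is proportional to $Z(X)\,dt$, where $dt$ is Haar measure on the interior edges. Call $\xi$ \emph{tame} if
\[
\E_\xi\Theta\le A_0:=2C_*/\epsilon.
\]
This condition is invariant under gauge transformations by powers of $z$. So whether $\sigma\xi$ is tame depends only on $\xi$ and $n(\sigma)$. Given the walls, the blocks are independent. Hence Lemma \ref{lem:moment} gives
\[
\Big\langle\prod_{B\in\mc A}\E_{\xi_B}\Theta_B\Big\rangle=\Big\langle\prod_{B\in\mc A}\Theta_B\Big\rangle\le(2C_*)^{|\mc A|}.
\]
Part (a) of Definition \ref{def:BF} follows from Markov's inequality.

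\emph{Step 2: the cost of a single site.} Let $\xi$ be tame. For a site $j\ne o$, set $\mathbf d_j:=N_0(\one_o-\one_j)$. The moves $q=\pm\mathbf d_j$ preserve both $\xi$ and $dt$. So for every bounded measurable $f$,
\begin{equation}\label{eq:RN}
\E_\xi\big[e^{\Phi_X(q)}f(q\cdot X)\big]=\E_\xi f(X).
\end{equation}
In particular $\E_\xi e^{\Phi_X(\pm\mathbf d_j)}=1$. By Lemma \ref{lem:add} and the inequality $s\le e^s$,
\[
N_0|u_j|\le e^{\Phi_X(\mathbf d_j)}+e^{\Phi_X(-\mathbf d_j)}+E_j+E_o+\eta.
\]
Let $Y_i:=\max|\theta_i|\le N_0|u_i|+E_i$, and set
\[
\Xi:=\avg_{i\in\mc I}Y_i+\avg_{j\in\mc J}Y_j+Y_o+\avg_{j\in\mc J}e^{\Phi_X(\mathbf d_j)}.
\]
We conclude that $\E_\xi\Xi\le5+3A_0$. With $A_1:=4(5+3A_0)/\epsilon$, we get
\begin{equation}\label{eq:Xi}
\PP_\xi(\Xi>A_1)\le\epsilon/4.
\end{equation}

Next apply \eqref{eq:RN} with $q=\mathbf d_j$ and with $f$ the indicator of $\{\Phi_X(-\mathbf d_j)<-s\}$, where $s>0$. Since $\Phi_{q\cdot X}(-q)=-\Phi_X(q)$, this gives
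\[
\PP_\xi(\Phi_X(\mathbf d_j)>s)\le e^{-s}\,\PP_\xi(\Phi_X(-\mathbf d_j)<-s)\le\frac{e^{-s}}s\,\E_\xi(Y_j+Y_o+\eta).
\]
Take $s=\log(\epsilon'k')$ for a fixed $\epsilon'>0$, and sum over $j\in\mc J$. The sum is at most $(5+4A_0)/(\epsilon'\log(\epsilon'k'))$. Thus, uniformly in tame $\xi$ and large $M$,
\begin{equation}\label{eq:max}
\frac1{k'}\max_{j\in\mc J}e^{\Phi_X(\mathbf d_j)}\longrightarrow0\quad\text{in probability as }k'\to\infty.
\end{equation}

\emph{Step 3: the decomposition.} For $n\in\mc N$, let $\tilde n_i\in\{0,\dots,N_0-1\}$ represent $n_i$. Then $s(n):=N_0^{-1}\sum_i\tilde n_i$ is an integer between $0$ and $6k$. For $J\subseteq\mc J$ with $|J|=s(n)$, put
\[
q(n,J):=\tilde n-N_0\one_J\in\Gamma.
\]
Fix any boundary condition $\xi_0$. For a block configuration $X_0$ with this boundary condition, define
\[
\bar Z_{X_0}(n):=\avg_{|J|=s(n)}Z(q(n,J)\cdot X_0).
\]
On $\partial B$ the move $q(n,J)$ is a twist with flux $n$, which does not depend on $J$. In the interior it preserves $dt$. Therefore
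\[
Z_B(\xi_0;n)=\int\bar Z_{X_0}(n)\,dt.
\]

Set $A_2:=A_1e^{A_1+1}+1$ and $A:=2A_2e^{48A_1}$. These constants do not depend on $k$. Call $X_0$ \emph{good} if there is an $A$-split function $g$ with rational-valued factors such that
\[
g\le\bar Z_{X_0}\le(1+\epsilon/2)g\quad\text{on }\mc N.
\]
Enumerate the countably many candidates $g$, and assign to each good $X_0$ the first one that works. Integrating the assigned function over the good $X_0$ gives a countable sum of $A$-split functions. Let $g^0\ge0$ be the rest of $Z_B(\xi_0;\cdot)$.

Suppose that twisting $\xi_0$ by the flux $n^*$ gives a tame boundary condition. To prove (b), it suffices to show that $X_0$ is good with probability at least $1-\epsilon/2$ under the law proportional to $\bar Z_{X_0}(n^*)\,dt$. This law can be sampled as follows. Choose $J^*\subseteq\mc J$ uniformly among the sets of size $s(n^*)$, and put $q^*:=q(n^*,J^*)$. Let $\xi$ be the image of $\xi_0$ under $q^*$; it is tame and does not depend on $J^*$. Sample $X\sim\PP_\xi$ independently of $J^*$, and set $X_0:=(-q^*)\cdot X$.

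\emph{Step 4: averaging over the monopoles.} For all $n$ and $J$ we have $q(n,J)-q^*\in\Gamma_0$. So Lemma \ref{lem:add}, applied to $X$, shows that
\begin{equation}\label{eq:product}
\bar Z_{X_0}(n)=\mathrm{const}\cdot e^{\eta_n}\prod_{i\in\mc I}e^{\theta_i(\tilde n_i-\tilde n_i^*)}\avg_{|J|=s(n)}\prod_{j\in J}\omega_j,\qquad|\eta_n|\le\eta.
\end{equation}
Here the constant does not depend on $n$, and
\[
\omega_j:=e^{\theta_j(-N_0)}\quad(j\notin J^*),\qquad\omega_j:=e^{-\theta_j(N_0)}\quad(j\in J^*).
\]
Let $\bar\omega:=\avg_{j\in\mc J}\omega_j$. We have the identity
\begin{equation}\label{eq:sym}
\avg_{|J|=s}\prod_{j\in J}\omega_j=\bar\omega^{\,s}\,\frac{p_\omega}{p_1}.
\end{equation}
In it, $p_\omega$ is the probability that $s$ independent samples from $\mc J$ with weights $\omega_j$ are distinct, and $p_1$ is the same probability for equal weights. For $s\le6k$, both lie between $1-36k^2\max_j\omega_j/(k'\bar\omega)$ and $1$.

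Suppose that $\Xi\le A_1$ and $\eta\le1$. Since $\omega_j\ge e^{-Y_j}$, Jensen's inequality gives $\bar\omega\ge e^{-A_1}$. For $j\notin J^*$, Lemma \ref{lem:add} gives $\omega_j\le e^{A_1+1}e^{\Phi_X(\mathbf d_j)}$. These sites therefore contribute at most $A_1e^{A_1+1}$ to $\bar\omega$, and \eqref{eq:max} controls the largest of their weights. For $j\in J^*$ we use $\omega_j\le e^{Y_j}$. Since $J^*$ is uniform and independent of $X$, we have $\E\sum_{j\in J^*}Y_j\le6k(5+3A_0)$. So $\sum_{j\in J^*}\omega_j/k'$ tends to zero in probability as $k'\to\infty$. Finally, $\E_\xi\eta\le A_0/\sqrt{\log M}$.

Now let $\epsilon'>0$. Combining these bounds with \eqref{eq:Xi}, we can choose first $k'$ and then $M$, depending only on $\epsilon,\epsilon',k$ and the model, so that with probability at least $1-\epsilon/2$,
\[
\Xi\le A_1,\qquad A_2^{-1}\le\bar\omega\le A_2,\qquad\eta\le\epsilon',\qquad\frac{36k^2\max_j\omega_j}{k'\bar\omega}\le\epsilon'.
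\]
On this event, \eqref{eq:product} and \eqref{eq:sym} show that, uniformly in $n\in\mc N$,
\[
\bar Z_{X_0}(n)=\mathrm{const}\cdot(1+O(\epsilon'))\prod_{i\in\mc I}e^{\theta_i(\tilde n_i-\tilde n_i^*)}\,\bar\omega^{\,\tilde n_i/N_0},
\]
with an absolute constant in the error term. The $i$th factor depends only on $n_i$, and the ratio of its maximum to its minimum is at most $A_2e^{2Y_i}$. Since $\sum_{i\in\mc I}Y_i\le6kA_1$, at most $k/4$ pinholes have $Y_i>24A_1$. The product is therefore $(A/2)$-split. Taking $\epsilon'$ small in terms of $\epsilon$, absorbing the constant into one factor, and approximating the factors by rational-valued ones, we see that $X_0$ is good. This proves (b).
\end{proof}

\begin{thebibliography}{CNS25b}

\bibitem[AG98]{AG98}
J.~Ambj{\o}rn and J.~Greensite.
Center disorder in the 3D Georgi--Glashow model.
{\em J. High Energy Phys.}, 05:004, 1998.

\bibitem[BM94]{BM94}
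J.~van den Berg and C.~Maes.
Disagreement percolation in the study of Markov fields.
{\em Ann. Probab.}, 22:749--763, 1994.

\bibitem[Cha26]{C26}
S.~Chatterjee.
A short proof of confinement in three-dimensional lattice gauge theories with a central $\mathrm U(1)$.
arXiv:2602.00436, 2026.

\bibitem[CNS25a]{CNSa}
S.~Cao, R.~Nissim, and S.~Sheffield.
Expanded regimes of area law for lattice Yang--Mills theories.
arXiv:2505.16585, 2025.

\bibitem[CNS25b]{CNSb}
S.~Cao, R.~Nissim, and S.~Sheffield.
Dynamical approach to area law for lattice Yang--Mills.
arXiv preprint, September 2025.

\bibitem[DF80]{DF80}
B.~Durhuus and J.~Fr\"ohlich.
A connection between $\nu$-dimensional Yang--Mills theory and $(\nu-1)$-dimensional, non-linear $\sigma$-models.
{\em Comm. Math. Phys.}, 75:103--151, 1980.

\bibitem[ES88]{ES88}
R.~G. Edwards and A.~D. Sokal.
Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm.
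{\em Phys. Rev. D}, 38:2009--2012, 1988.

\bibitem[FILS78]{FILS78}
J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, and B.~Simon.
Phase transitions and reflection positivity. I. General theory and long range lattice models.
{\em Comm. Math. Phys.}, 62:1--34, 1978.

\bibitem[Fr\"o79]{F79}
J.~Fr\"ohlich.
Confinement in $\mathbb Z_n$ lattice gauge theories implies confinement in $\mathrm{SU}(n)$ lattice Higgs theories.
{\em Phys. Lett. B}, 83:195--198, 1979.

\bibitem[GM82]{GM82}
M.~G\"opfert and G.~Mack.
Proof of confinement of static quarks in 3-dimensional $\mathrm U(1)$ lattice gauge theory for all values of the coupling constant.
{\em Comm. Math. Phys.}, 82:545--606, 1982.

\bibitem[MP79]{MP79}
G.~Mack and V.~B. Petkova.
Comparison of lattice gauge theories with gauge groups $\mathbb Z_2$ and $\mathrm{SU}(2)$.
{\em Ann. Physics}, 123:442--467, 1979.

\bibitem[MP80]{MP80}
G.~Mack and V.~B. Petkova.
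Sufficient condition for confinement of static quarks by a vortex condensation mechanism.
{\em Ann. Physics}, 125:117--134, 1980.

\bibitem[OS78]{OS78}
K.~Osterwalder and E.~Seiler.
Gauge field theories on a lattice.
{\em Ann. Physics}, 110:440--471, 1978.

\bibitem[Pol77]{P77}
A.~M. Polyakov.
Quark confinement and topology of gauge theories.
{\em Nuclear Phys. B}, 120:429--458, 1977.

\bibitem[tH78]{tH78}
G.~'t~Hooft.
On the phase transition towards permanent quark confinement.
{\em Nuclear Phys. B}, 138:1--25, 1978.

\bibitem[Tom26]{T26}
T.~S. Tomar.
Area law for three-dimensional $\mathrm U(1)$ lattice gauge theory with the Wilson action at every coupling.
arXiv:2611.38488, 2026.

\bibitem[\"UY08]{UY08}
M.~\"Unsal and L.~G. Yaffe.
Center-stabilized Yang--Mills theory: confinement and large $N$ volume independence.
{\em Phys. Rev. D}, 78:065035, 2008.

\bibitem[Wil74]{W74}
K.~G. Wilson.
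Confinement of quarks.
{\em Phys. Rev. D}, 10:2445--2459, 1974.

\end{thebibliography}

\end{document}
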